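\documentclass[12pt]{amsart}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{thmtools,thm-restate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}

\begin{document}

\title[Loop spaces at varying primes]{Loop spaces of finite complexes at varying primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Anick conjectured that, at almost all primes, the loop space of a simply connected finite complex is a product of spheres, loop spaces of spheres and Cohen--Moore--Neisendorfer spaces. We construct an $8$-dimensional complex for which this fails at every odd prime.

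In the positive direction, we show that $\Sigma^2\Omega X$ is $p$-locally a wedge of spheres and Moore spaces whenever $p>\dim X$. This answers a question of McGibbon and Wilkerson on Steenrod operations. We also obtain Anick's decomposition at every prime $p>\dim X+1$ at which the loop space homology is torsion-free.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a simply connected finite complex and let $p$ be an odd prime. We write $P^{k+1}(N)=S^k\cup_N e^{k+1}$ for the Moore space. Let $S^{2n+1}\{p^r\}$ be the homotopy fibre of the degree $p^r$ map on $S^{2n+1}$, and let $T^{2n+1}\{p^r\}$ be the indecomposable factor of $\Omega P^{2n+1}(p^r)$ containing the bottom cell \cite{CMN79,CMN87}. We say that $\Omega X$ has an \emph{Anick decomposition at $p$} if it is $p$-locally equivalent to a product, of finite type, of spaces from the list
\begin{equation}\label{eq:list}
S^{2n-1},\qquad \Omega S^{2n+1},\qquad S^{2n+1}\{p^r\},\qquad T^{2n+1}\{p^r\}\qquad(n,r\geq1).
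\end{equation}
\emph{Anick's conjecture} \cite{An92} asserts that for each $X$ such a decomposition exists at all but finitely many primes.

The conjecture is known for several large classes. McGibbon and Wilkerson \cite{MW} obtained the decomposition for rationally elliptic complexes, and Anick \cite{An92} for two-cones. More recently, Stanton and Vylegzhanin \cite{SV} proved it for moment-angle complexes and many other polyhedral products. The torsion spaces in \eqref{eq:list} cannot be omitted, since Anick \cite{An86} and Avramov \cite{Av} found finite complexes whose loop space homology has $p$-torsion for every $p$.

Our first result is that the conjecture is false.

\begin{restatable*}{theorem}{mainthm}\label{thm:main}
There is a simply connected finite complex $X$ of dimension $8$ such that for every odd prime $p$ the following holds.
\begin{enumerate}
\item $\Omega X$ has no Anick decomposition at $p$.
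\item $\Sigma\Omega X$ is not $p$-locally a wedge of spheres and Moore spaces.
\end{enumerate}
\end{restatable*}

Our construction resembles one in Katth\"an's work \cite{Ka} on the Golod property in varying characteristic. There, a cell attached by a map of degree $N$ has two effects: it creates torsion, and it makes a product equal to $N$ times a generator. Two copies of the resulting complex are combined, and further cells are added which remove unwanted products but leave the relevant homology unchanged.

We play two similar effects against each other. Consider an even-dimensional integral cohomology class $x$ of order $p$. In a product of spaces from \eqref{eq:list}, the power $x^p$ is $p!$ times a class killed by $p$, so it vanishes. But if $x$ comes from a Moore space whose Whitehead products have been killed, then $x^p\neq0$. This is the behaviour of the cohomology of the spaces constructed in \cite{An93,GT}. The difficulty is to kill these products for infinitely many Moore spaces using finitely many cells. We do so by attaching cells to a product of two copies of the Anick--Avramov complex, each enlarged by a sphere.

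It is then natural to ask how much of the conjecture survives. One of its consequences would be that the reduced powers $\mathcal P^i$, $i>0$, vanish on $H^*(\Omega X;\FF_p)$ for almost all $p$. Whether they do is a question going back to McGibbon and Wilkerson \cite{MW}. The closest general results that we know of are Anick's theorem \cite{An89} that $p$-th powers vanish in $\tilde H^*(\Omega X;\FF_p)$ for large $p$, and Scott's description \cite{Sc} of the loop space homology modulo torsion as an enveloping algebra. Our second result answers the question. It also shows that \autoref{thm:main} cannot be pushed to a second suspension, and that every counterexample needs torsion at infinitely many primes.

\begin{restatable*}{theorem}{splitthm}\label{thm:split}
Let $X$ be a simply connected finite complex of dimension $d\geq2$ and let $p$ be a prime.
\begin{enumerate}
\item If $2p\geq d+3$, then $\Sigma^\infty\Omega X$ is $p$-locally a wedge of spheres and Moore spectra. In particular, $\mathcal P^i=0$ on $H^*(\Omega X;\FF_p)$ for all $i>0$.
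\item If $p>d$, then $\Sigma^2\Omega X$ is $p$-locally a wedge of spheres and Moore spaces.
\item If $p>d+1$ and $H_*(\Omega X;\ZZ)$ has no $p$-torsion, then $\Omega X$ is $p$-locally a product of odd spheres and loop spaces of odd spheres.
\end{enumerate}
\end{restatable*}

Section~\ref{sec:prelim} contains background material and two lemmas on $p$-th powers. Both theorems are proved in Section~\ref{sec:proof}. Section~\ref{sec:examples} illustrates them with two small complexes, and Section~\ref{sec:remarks} contains a remark on manifolds and a question.

\section{Preliminaries about loop spaces and $p$-th powers}\label{sec:prelim}
From now on $p$ is an odd prime. We refer to \cite{Ne} for localization, Samelson products, the Hilton--Milnor theorem and the James construction $JC=\bigcup_k J_kC\simeq\Omega\Sigma C$. We will use the following standard facts.
\begin{enumerate}
\item[(F1)] For a homotopy pushout of spaces over a fixed base, the homotopy fibres again form a homotopy pushout \cite{Ma}.
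\item[(F2)] Let $F$ be the homotopy fibre of the collapse map $B\vee S^{m+1}\to B$. Let $f\colon S^m\to\Omega(B\vee S^{m+1})$ be adjoint to the inclusion of the sphere. Conjugating $f$ by loops in $B$ gives a map $\kappa\colon S^m\wedge(\Omega B)_+\to\Omega F$, whose adjoint $S^{m+1}\wedge(\Omega B)_+\to F$ is an equivalence.
\item[(F3)] If a fibration $F\to X\to B$ of simply connected spaces has a section, then $\Omega F\to\Omega X$ has a left homotopy inverse.
\item[(F4)] Let $W$ be a $p$-local simply connected space, or a $p$-local connective spectrum, of finite type. If all Hurewicz maps $\pi_n(W)\to\tilde H_n(W)$ are split surjective, then $W$ is a wedge of spheres and Moore spaces (or spectra). Indeed, each section is realized by a map from a Moore space, and the sum of these maps is a homology isomorphism.
\end{enumerate}
The torsion in our example is supplied by the following result.

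\begin{theorem}[Anick \cite{An86}, Avramov \cite{Av}]\label{thm:AA}
There is a simply connected finite complex $B$ of dimension $4$ such that $H_*(\Omega B;\ZZ)$ has $p$-torsion for every prime $p$.
\end{theorem}

Next we describe the obstruction to an Anick decomposition.

\begin{lemma}\label{lem:zero}
Let $C_1,C_2,\dotsc$ be connected complexes of finite type whose reduced diagonals $C_i\to C_i\wedge C_i$ are null-homotopic, and whose connectivities tend to infinity. Let $W$ be a $p$-local retract of $\prod_i\Omega\Sigma C_i$. If $n,r\geq1$ and $x\in H^{2n}(W;\Zp)$ satisfies $p^rx=0$, then $p^{r-1}x^p=0$.
\end{lemma}
\begin{proof}
We may assume that $W$ is the product itself. As only finitely many degrees matter, we may replace it by a finite product of spaces $J_kC_i$. By the James splitting, the quotient map $C_i^k\to J_kC_i$ has a stable right inverse. So has a product of such maps, which is therefore injective in cohomology. After renaming, we may thus assume that $W=C_1\times\dots\times C_l$.

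Now $\tilde H^*(W;\Zp)=\bigoplus_S\tilde H^*(\bigwedge_{i\in S}C_i;\Zp)$, where $S$ runs over the non-empty subsets of $\{1,\dots,l\}$. Write $x=\sum_S x_S$ accordingly. Then $p^rx_S=0$. Also $x_S^2=0$, since the reduced diagonal of $\bigwedge_{i\in S}C_i$ is null-homotopic. The $x_S$ commute, so $x^p$ is $p!$ times their $p$-th elementary symmetric function. The latter is killed by $p^r$.
\end{proof}

\begin{corollary}\label{cor:obstruction}
Assume that there are $n,r\geq1$ and $x\in H^{2n}(\Omega X;\Zp)$ with
\begin{equation}\label{eq:bad}
p^rx=0\qquad\text{and}\qquad p^{r-1}x^p\neq0 .
\end{equation}
Then $\Omega X$ has no Anick decomposition at $p$, and $\Sigma\Omega X$ is not $p$-locally a wedge of spheres and Moore spaces.
\end{corollary}
\begin{proof}
Let $C$ be a wedge of connected spheres and Moore spaces $P^k(p^s)$. Its reduced diagonal is null-homotopic. This is clear on the summands which are suspensions. On $P^2(p^s)$ the reduced diagonal is classified by the square of a generator of $H^1(P^2(p^s);\ZZ/p^s)$, which is zero because $p$ is odd.

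The spaces in \eqref{eq:list} are $p$-local retracts of $\Omega S^{2n}$, $\Omega S^{2n+1}$, $\Omega P^{2n+2}(p^r)$ and $\Omega P^{2n+1}(p^r)$, respectively \cite{CMN79,CMN87}. So Lemma~\ref{lem:zero} rules out an Anick decomposition. It also rules out a $p$-local equivalence $\Sigma\Omega X\simeq\Sigma C$, because $\Omega X$ is a retract of $\Omega\Sigma\Omega X$.
\end{proof}

The next lemma produces classes satisfying \eqref{eq:bad}. Its proof is a variant of Browder's computation of higher Bocksteins of $p$-th powers \cite{Br}.

\begin{lemma}\label{lem:nonzero}
Let $F$ be simply connected, let $n\geq1$, and let $x\in H^{2n}(\Omega F;\ZZ)$ be the cohomology suspension of a class in $H^{2n+1}(F;\ZZ)$. Let $v\in H_{2n}(\Omega F;\ZZ/p^r)$, and let $u\in H_{2n-1}(\Omega F;\ZZ)$ be its Bockstein. Assume that $\langle x,v\rangle$ is a unit and that $vu=uv$ in the Pontryagin ring $H_*(\Omega F;\FF_p)$. Then $p^{r-1}x^p\neq0$ in $H^*(\Omega F;\Zp)$.
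\end{lemma}
\begin{proof}
Let $\Gamma$ be a Kan loop group of $F$ and let $A$ be its complex of normalized integral chains. With the shuffle product and the Alexander--Whitney coproduct, $A$ is a differential graded bialgebra \cite{EM}.

As $x$ is a cohomology suspension, it is induced by a homomorphism of simplicial groups $\Gamma\to K(\ZZ,2n)$. So it is represented by a cocycle $\omega$ which is a group homomorphism $\Gamma_{2n}\to\ZZ$ vanishing on degenerate simplices. A shuffle product of two simplices of positive dimension is a signed sum of products of two degenerate simplices. Hence
\[\omega(aa')=\omega(a)\varepsilon(a')+\varepsilon(a)\omega(a')\qquad(a,a'\in A),\]
where $\varepsilon$ is the augmentation. Since the multiplication of $A$ is a map of coalgebras and $\omega$ has even degree, the cup powers satisfy $\omega^k(aa')=\sum_i\binom ki\omega^i(a)\omega^{k-i}(a')$. In other words,
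\[\chi\colon A\to\QQ[t],\qquad \chi(a)=\sum_{k\geq0}\omega^k(a)\,\frac{t^k}{k!}\]
is a ring homomorphism.

Represent $v$ and $u$ by chains of the same name with $\partial v=p^ru$. By assumption, $\lambda:=\omega(v)$ is prime to $p$, and there is a chain $b\in A_{4n}$ with $\partial b\equiv vu-uv \pmod p$. We have
\[\partial(v^p)=p^r\sum_{i=0}^{p-1}v^iuv^{p-1-i}
=p^r\Bigl(p\,uv^{p-1}+\sum_{j=0}^{p-2}(p-1-j)\,v^j(vu-uv)v^{p-2-j}\Bigr).\]
Therefore the chain
\[z:=v^p-p^r\sum_{j=0}^{p-2}(p-1-j)\,v^j\,b\,v^{p-2-j}\]
satisfies $\partial z\equiv0\pmod{p^{r+1}}$. Applying $\chi$ gives
\[\omega^p(z)=p!\,\Bigl(\lambda^p-p^r\binom p2\lambda^{p-2}\,\frac{\omega^2(b)}2\Bigr),\]
which has $p$-adic valuation $1$. So $p^{r-1}\omega^p(z)$ is not divisible by $p^{r+1}$. On the other hand, the value of every $\Zp$-valued coboundary on $z$ is divisible by $p^{r+1}$.
\end{proof}

\section{Proofs of the two theorems}\label{sec:proof}
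We begin with the counterexample. The proof of \autoref{thm:split} is independent of it and takes up the remaining two subsections.

\subsection{The counterexample}
Let $B$ be a simply connected finite complex and let $m\geq2$. Put
\[B'=B\vee S^m,\qquad B''=B\vee S^{m+1},\]
and write $\rho$ for both collapse maps onto $B$. Define $\psi\colon B'\times S^1\to B''$ by
\[\psi(y,t)=\begin{cases}y&\text{if }y\in B,\\ y\wedge t\in S^{m+1}&\text{if }y\in S^m.\end{cases}\]
Attach $B'\times D^2$ to $B'\times B''$ along the map $(y,t)\mapsto(y,\psi(y,t))$ defined on $B'\times S^1$, and call the result $X_0$. The boundary of the disc $\{*\}\times D^2$ is sent to the base point, so this disc becomes a sphere $S^2\subset X_0$. We kill its Whitehead square and set
\[X(B,m):=X_0\cup_{[\iota_2,\iota_2]}e^4 .\]
This space has the homotopy type of a simply connected finite complex. We abbreviate it to $X$ in the next two lemmas.

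Define $\pi\colon X\to B'\times B$ as $\mathrm{id}\times\rho$ on $B'\times B''$, as $(y,t)\mapsto(y,\rho(y))$ on $B'\times D^2$, and as the constant map on the last cell. These maps are compatible because $\rho\psi(y,t)=\rho(y)$. The inclusion $B'\times B\subset B'\times B''$ is a section of $\pi$. Let $F$ be the homotopy fibre of $\pi$, which is simply connected. Let $F''$ be the homotopy fibre of $\rho\colon B''\to B$. The inclusion $\{*\}\times B''\subset X$ induces a map $j\colon F''\to F$.

We first check that the new cells do not disturb the cohomology of $F''$.

\begin{lemma}\label{lem:retract}
The map $j$ has a stable left inverse.
\end{lemma}
\begin{proof}
Let $F_0$ be the homotopy fibre of $\pi|_{X_0}$. By (F1), the homotopy fibre of the projection $X_0\to B'$ is its actual fibre $B''\vee S^2$ over the base point. Hence $F_0$ is the homotopy fibre of the map $B''\vee S^2\to B$ which is $\rho$ on $B''$ and constant on $S^2$. Collapsing $S^2$ gives a left inverse of $F''\to F_0$.

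Put $L=S^2\cup_{[\iota_2,\iota_2]}e^4$ and $U=\Omega(B'\times B)$. Since $X=X_0\cup_{S^2}L$ and $\pi$ is constant on $L$, (F1) shows that $F_0\to F$ is a homotopy pushout of the inclusion $S^2\times U\to L\times U$. This inclusion has a stable left inverse, because Whitehead products suspend to zero. Pushouts inherit left inverses.
\end{proof}

Now we show that the new cells kill infinitely many products at once. Let $\kappa\colon S^m\wedge(\Omega B)_+\to\Omega F''$ be as in (F2).

\begin{lemma}\label{lem:commute}
Any two classes in the image of
\[(\Omega j\circ\kappa)_*\colon\tilde H_*(S^m\wedge(\Omega B)_+;\FF_p)\to H_*(\Omega F;\FF_p)\]
commute in the graded sense.
\end{lemma}
\begin{proof}
By (F3) we may compute in the ring $H:=H_*(\Omega X;\FF_p)$. Let $\iota_m$, $\iota_{m+1}$ and $\iota_2$ be the homotopy classes of the spheres $S^m\subset B'$, $S^{m+1}\subset B''$ and $S^2\subset X_0$. Let $s$, $f$ and $e$ be the Hurewicz images in $H$ of their adjoints. Recall that Whitehead products correspond, up to sign, to graded commutators in $H$. In particular $2e^2=0$, so the graded derivation $D:=[e,-]$ satisfies $D^2=0$.

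We claim that $Ds=\pm f$. The top cell of $S^m\times D^2$ is attached by an element $\alpha$ of
\[\pi_{m+1}\bigl((S^m\times S^{m+1})\vee S^2\bigr)\cong\pi_{m+1}(S^m\vee S^2)\oplus\pi_{m+1}(S^{m+1}),\]
where the isomorphism is induced by the two projections. The first component of $\alpha$ is the attaching map of the top cell of $S^m\times S^2$. The second component is $(y,t)\mapsto y\wedge t$ on $D^m\times S^1$ and is constant on $S^{m-1}\times D^2$, so it has degree $\pm1$. Thus $[\iota_m,\iota_2]=\pm\iota_{m+1}$ in $\pi_{m+1}(X)$, which proves the claim.

Let $\Omega B$ act on $\Omega X$ by conjugation through the diagonal map $B\to B'\times B''\subset X$. This makes $H$ a module algebra over the Hopf algebra $H_*(\Omega B;\FF_p)$. For $y\in B$ the point $\psi(y,t)$ does not depend on $t$. So $B\times D^2\to X$ factors through a map $B\times S^2\to X$, which restricts to the diagonal on $B$ and to $\iota_2$ on $S^2$. Hence $g\cdot e=\varepsilon(g)e$ for all $g\in H_*(\Omega B;\FF_p)$. It follows that $D$ commutes with the action up to sign, so for homogeneous $g$ we get
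\[D(g\cdot s)=\pm\,g\cdot f .\]

On $\Omega B'\times\Omega B''$ the action preserves both factors. Thus, for homogeneous $g$ and $h$, the class $g\cdot s$ comes from $\Omega B'$, the class $h\cdot f$ comes from $\Omega B''$, and consequently $[g\cdot s,h\cdot f]=0$. Apply $D$ to this equation. As $D(h\cdot f)=\pm D^2(h\cdot s)=0$, we obtain
\[[g\cdot f,h\cdot f]=0 .\]
By the definition of $\kappa$, the classes $g\cdot f$ span the image in question.
\end{proof}

\begin{proposition}\label{prop:bad}
Assume that $H_k(\Omega B;\ZZ)$ has a direct summand $\ZZ/p^r$, $r\geq1$, and that $k+m+1=2n$ is even. Then $H^{2n}(\Omega X(B,m);\Zp)$ contains a class satisfying \eqref{eq:bad}.
\end{proposition}
\begin{proof}
By the universal coefficient theorem, there are classes $g\in H_{k+1}(\Omega B;\ZZ/p^r)$ and $\eta\in H^{k+1}(\Omega B;\ZZ)$ with $p^r\eta=0$ and $\langle\eta,g\rangle=1$. By (F2), the $(m+1)$-fold suspension of $\eta$ is a class in $H^{2n+1}(F'';\ZZ)$. By Lemma~\ref{lem:retract}, it equals $j^*\xi$ for some $\xi\in H^{2n+1}(F;\ZZ)$ with $p^r\xi=0$. Let $x$ be the cohomology suspension of $\xi$, so that $p^rx=0$.

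Let $v\in H_{2n}(\Omega F;\ZZ/p^r)$ be the image of the $m$-fold suspension of $g$ under $\Omega j\circ\kappa$. Then $\langle x,v\rangle=\pm1$. The mod $p$ reductions of $v$ and of its Bockstein both lie in the image of $(\Omega j\circ\kappa)_*$. They commute by Lemma~\ref{lem:commute}, because $v$ has even degree. So Lemma~\ref{lem:nonzero} gives $p^{r-1}x^p\neq0$. Finally, pull $x$ back along the retraction $\Omega X(B,m)\to\Omega F$ provided by (F3).
\end{proof}

\mainthm
\begin{proof}
Let $B$ be as in \autoref{thm:AA}, and let $X$ be a complex of the homotopy type of $X(B,2)\vee X(B,3)$. For $m\leq3$, both $B'$ and $B''$ have dimension $4$, so $X$ can be taken finite of dimension $8$.

Given $p$, some $H_k(\Omega B;\ZZ)$ has a summand $\ZZ/p^r$, as these groups are finitely generated. Choose $m\in\{2,3\}$ such that $k+m$ is odd. Since $X(B,m)$ is a retract of $X$, the claim follows from Proposition~\ref{prop:bad} and Corollary~\ref{cor:obstruction}.
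\end{proof}

\subsection{Splitting the Hurewicz map}
For the rest of this section, $X$ is as in \autoref{thm:split} and $2p\geq d+3$. Spaces and spectra are localized at $p$. Homology has coefficients in $\Zp$ unless others are shown, and in this subsection it is reduced.

The first positive stable stem with $p$-torsion is the $(2p-3)$-rd. Together with the Freudenthal theorem, this gives the following.
\begin{enumerate}
\item[(H)] Let $E$ be an $(n-1)$-connected spectrum, or an $(n-1)$-connected space with $n\geq d+1$. Then $\pi_i(E)\to H_i(E)$ is bijective for $i<n+d$ and surjective for $i=n+d$.
\end{enumerate}
We will see that the part of the homology of $\Sigma\Omega X$ in degrees $\geq n$ is carried by free $\Omega X$-cells of dimensions $n,\dots,n+d-1$. This allows us to use (H) in every degree.

Let $G$ be a topological group with $BG\simeq X$. By a $G$-space, $G$-spectrum or $G$-complex we mean a homotopy coherent diagram, indexed by $BG$, of pointed spaces, spectra or chain complexes. Functorial constructions, such as connective covers, Postnikov sections and the reduced chain complex $C(-)$, apply to these objects. We write $H^G_*$ for the homology of the (reduced) homotopy orbits. For a $G$-complex $M$ with homology bounded below, there is a spectral sequence converging to $H^G_*(M)$ whose $E^2$-term is the unreduced homology of $X$ with constant coefficients $H_*(M)$. It yields:
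\begin{enumerate}
\item[(a)] If $H_i(M)=0$ for $i<n$, then $H_i^G(M)=0$ for $i<n$ and $H^G_n(M)=H_n(M)$. In particular, $H^G_*(M)=0$ implies $H_*(M)=0$.
\item[(b)] If $H_i(M)=0$ for $i>n$, then $H^G_i(M)=0$ for $i>n+d$.
\end{enumerate}
Let $Y$ be the mapping cone of the $G$-map $G_+\to S^0$. Its underlying space is $\Sigma\Omega X$, and $H^G_*(Y)=H_*(X)$. Applying (b) to the last term of the cofibre sequence $\tau_{\geq n}C(Y)\to C(Y)\to\tau_{<n}C(Y)$, we find that
\begin{equation}\label{eq:window}
H^G_i(\tau_{\geq n}C(Y))=0\qquad\text{for } n\geq2\text{ and } i>n+d-2 .
\end{equation}

Let $E$ be a connective $G$-spectrum or a simply connected $G$-space, equipped with a $G$-map $C(E)\to C(Y)$. We call $E$ an \emph{$n$-tail} if it is $(n-1)$-connected and $H_i(E)\to H_i(Y)$ is bijective for all $i\geq n$. Here and below, $n\geq2$ for spectra and $n\geq d+1$ for spaces.

\begin{lemma}\label{lem:tail}
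Let $Z$ be an $(n-1)$-connected $G$-spectrum or $G$-space with a $G$-map $C(Z)\to C(Y)$. Assume that $H_i(Z)\to H_i(Y)$ is bijective for $n\leq i\leq n+d-2$ and surjective for $i=n+d-1$. Then there is a $G$-map $E\to Z$ such that $E$, with the induced map to $C(Y)$, is an $n$-tail. Moreover, $E$ is built from free $G$-cells of dimension at most $n+d-1$.
\end{lemma}
\begin{proof}
Put $t=n+d-2$. By successively attaching $p$-local cells $G_+\wedge D^i$ with $n\leq i\leq t$, we obtain a $t$-connected $G$-map $E_0\to Z$. By (a), the map $H^G_i(E_0)\to H^G_i(Z)$ is bijective for $i<t$ and surjective for $i=t$. Its kernel $N$ in degree $t$ is a submodule of the top cellular chain group, so it is free. By the relative Hurewicz theorem and (a), we have a surjection
\[\pi_{t+1}(Z,E_0)\cong H_{t+1}(Z,E_0)\cong H^G_{t+1}(Z,E_0)\to N .\]
Attach free $(t+1)$-cells along lifts of a basis of $N$. This gives a $G$-map $E\to Z$ which is bijective on $H^G_i$ for $i\leq t$, while $H^G_i(E)=0$ for $i>t$.

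The map $C(Z)\to C(Y)$ lifts to $\tau_{\geq n}C(Y)$. By assumption, the cofibre of the lift has no homology in degrees $\leq t+1$. So the lift is bijective on $H^G_i$ for $i\leq t$, by (a). In view of \eqref{eq:window}, the composite $C(E)\to\tau_{\geq n}C(Y)$ is bijective on $H^G_i$ for all $i$. By (a) again, it is a homology isomorphism.
\end{proof}

\begin{lemma}\label{lem:spherical}
If $E$ is an $n$-tail, then $\pi_i(E)\to H_i(E)$ is split surjective for all $i$.
\end{lemma}
\begin{proof}
Let $Z$ be the $n$-connected cover of $E$. By (H), applied to both $E$ and $Z$, the map $H_i(Z)\to H_i(E)$ is bijective for $n+1\leq i\leq n+d-1$ and surjective for $i=n+d$. So Lemma~\ref{lem:tail} provides an $(n+1)$-tail mapping to $E$. By iteration, for every $i\geq n$ there is an $i$-tail $E'$ with a map $E'\to E$ compatible with the maps to $C(Y)$. The composite $H_i(E)\cong H_i(E')\cong\pi_i(E')\to\pi_i(E)$ is the required section.
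\end{proof}

The spectrum $\Sigma^\infty Y$ is a $2$-tail. To find a tail which is a space, we separate homology from Whitehead products in low degrees. Let $q\in\ZZ$ be a primitive root modulo $p$. Let $\theta$ be the $G$-self-map of $\Sigma Y=S^1\wedge Y$ given by a map of degree $q$ on $S^1$.

\begin{lemma}\label{lem:eigen}
For $i\leq2p-1$, there is a $\theta$-invariant decomposition $\pi_i(\Sigma Y)=\ker(\theta-q)\oplus K_i$ such that $\theta-q$ is bijective on $K_i$. The Hurewicz map sends $\ker(\theta-q)$ isomorphically onto $H_i(\Sigma Y)$.
\end{lemma}
\begin{proof}
Put $W=\Sigma Y$. We use the Goodwillie tower of the identity \cite{Go,Jo,AM}. This is a natural tower of spaces $P_kW$ under $W$, with $P_1W=\Omega^\infty\Sigma^\infty W$. The fibre of $P_kW\to P_{k-1}W$ is $\Omega^\infty((\mathcal D_k\wedge W^{\wedge k})_{h\Sigma_k})$, where the $\Sigma_k$-spectrum $\mathcal D_k$ is non-equivariantly a wedge of $(1-k)$-spheres. As $W$ is $2$-connected, the map $W\to P_kW$ is $(2k+3)$-connected.

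For $k<p$, the homotopy groups of the $k$-th fibre are the $\Sigma_k$-coinvariants of $\pi_*(\mathcal D_k\wedge W^{\wedge k})$, so $\theta$ acts on them by $q^k$. For $2\leq k\leq p-1$ the number $q^k-q$ is a unit. By the five lemma, $\theta-q$ is therefore bijective on $K_i:=\pi_i(\Phi)$, where $\Phi$ is the fibre of $P_{p-1}W\to P_1W$. On the other hand, $\theta-q$ vanishes on $\pi_*(P_1W)$. It follows that the connecting maps of this fibration are zero, and that $\pi_i(P_{p-1}W)=\ker(\theta-q)\oplus K_i$ with $\ker(\theta-q)\cong\pi_i(P_1W)$. For $i\leq2p-1$ we have $\pi_i(W)=\pi_i(P_{p-1}W)$ and $\pi_i(P_1W)=H_i(W)$.
\end{proof}

\begin{proposition}\label{prop:james}
If $p>d$, then for every $i$ the composite
\[h\colon\pi_i(J_dY)\to\pi_i(\Omega\Sigma Y)=\pi_{i+1}(\Sigma Y)\to H_{i+1}(\Sigma Y)=H_i(Y)\]
is split surjective.
\end{proposition}
\begin{proof}
Since $Y$ is simply connected, the $G$-map $J_dY\to\Omega\Sigma Y$ is $(2d+1)$-connected. Also $2d+1\leq2p-1$. So for $i\leq2d$ the claim follows from Lemma~\ref{lem:eigen}.

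Let $V$ be the $d$-connected cover of $\Omega\Sigma Y$. By the Freudenthal theorem, $\Omega^\infty$ is an equivalence between the homotopy theories of spectra and of pointed spaces with homotopy concentrated in degrees $d+1,\dots,2d$. Hence the $2d$-th Postnikov section of $V$ is $\Omega^\infty T$ for a $G$-spectrum $T$, and $\theta$ induces a $G$-self-map of $T$. Let $T'$ be the mapping telescope of $\theta-q\colon T\to T$, and let $Z$ be the homotopy fibre of the $G$-map $V\to\Omega^\infty T'$.

By Lemma~\ref{lem:eigen}, for $d+1\leq i\leq2d$ the map $\pi_i(V)\to\pi_i(T')$ is the projection onto $K_{i+1}$. So $Z$ is $d$-connected, and $\pi_i(Z)=\ker(\theta-q)$ in this range. The adjoint $\Sigma Z\to\Sigma Y$ of $Z\to\Omega\Sigma Y$ induces a $G$-map $C(Z)\to C(Y)$. By (H) and Lemma~\ref{lem:eigen}, it is bijective on $H_i$ for $d+1\leq i\leq2d$.

Now Lemma~\ref{lem:tail} gives a $(d+1)$-tail $E\to Z$, built from free $G$-cells of dimension at most $2d$. By obstruction theory, the $G$-map $E\to\Omega\Sigma Y$ lifts to $J_dY$. Thus $\pi_i(E)\to H_i(E)\to H_i(Y)$ factors through $h$. For $i\geq d+1$ this composite is split surjective by Lemma~\ref{lem:spherical}.
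\end{proof}

\subsection{The torsion-free case}
The finite stage $J_d$ in Proposition~\ref{prop:james} lets us remove one more suspension if there is no torsion. The reason is the following consequence of the classical decomposition of $\Omega J_dS^{2k}$, whose proof we recall. For a space $K$, let $\sigma_K\colon K\to\Omega J_d\Sigma K$ be adjoint to the inclusion.

\begin{lemma}\label{lem:inject}
Let $p>d+1$, and let $K$ be a simply connected complex such that $\Sigma K$ is a finite wedge of spheres. If $\varphi\in\pi_i(K)$ satisfies $\sigma_K\circ\varphi=0$, then $\Sigma\varphi=0$.
\end{lemma}
\begin{proof}
Recall Serre's splitting $\Omega S^{2k}\simeq S^{2k-1}\times\Omega S^{4k-1}$. Together with the Hilton--Milnor theorem, it shows that $\Omega\Sigma K$ is a product of spaces $T$ of the form $S^{2k-1}$ or $\Omega S^{2k+1}$. By naturality of $\sigma$, each component $S^i\to K\to\Omega\Sigma K\to T$ of the adjoint of $\Sigma\varphi$ is killed by $\sigma_T$. So it suffices to show that $\sigma_T$ is injective on homotopy groups.

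For $T=\Omega S^{2k+1}$, compose $\sigma_T$ with $\Omega J_d\Sigma T\to\Omega^2\Sigma^2T\to\Omega^2S^{2k+2}$, where the last map is induced by evaluation. The result is the loop of the suspension map $S^{2k+1}\to\Omega S^{2k+2}$, which has a left inverse.

For $T=S^{2k-1}$, write $J_l=J_lS^{2k}$ with $l\in\{d,d+1\}$. Since $2\leq l<p$, we have $H^*(J_l;\FF_p)=\FF_p[w]/(w^{l+1})$. The Eilenberg--Moore spectral sequence of algebras for $H_*(\Omega J_l;\FF_p)$ thus starts with $\Lambda(a)\otimes\FF_p[c_l]$, where $|a|=2k-1$ and $|c_l|=2k(l+1)-2$. It collapses for degree reasons. In particular, $c_d$ maps to zero in $H_*(\Omega J_{d+1};\FF_p)$. By the relative Hurewicz theorem, $c_d$ is therefore a unit multiple of the Hurewicz image of the adjoint of the attaching map $\gamma$ of the top cell of $J_{d+1}$. Hence the product of $\sigma_T$ and $\Omega\gamma$ is a mod $p$ homology isomorphism
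\[S^{2k-1}\times\Omega S^{2k(d+1)-1}\to\Omega J_d .\]
It is thus a $p$-local equivalence, and $\sigma_T$ has a left inverse.
\end{proof}

\splitthm
\begin{proof}
Each of the three hypotheses implies that $p$ is odd and $2p\geq d+3$.

(1) Apply Lemma~\ref{lem:spherical} to the $2$-tail $\Sigma^\infty Y$, and use (F4). The reduced powers are stable operations which raise the degree by more than $1$, so they vanish on spheres and Moore spectra.

(2) By Proposition~\ref{prop:james}, all Hurewicz maps of $\Sigma Y\simeq\Sigma^2\Omega X$ are split surjective. So (F4) applies.

(3) The $H$-space $\Omega X$ has a free fundamental group over $\Zp$, so it is the product of a torus and a simply connected space $K$. As the homology of $K$ is free, $K$ has a $p$-local cell structure with zero differentials. We show by induction on $n$ that the suspension $\Sigma K^n$ of the $n$-skeleton is a wedge of spheres.

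Since $K$ is a retract of $\Omega X$, Proposition~\ref{prop:james} shows that $h\colon\pi_{n+1}(J_d\Sigma K)\to H_n(K)$ is surjective. By cellular approximation, so is its composite with the map from $\pi_{n+1}(J_d\Sigma K^n)$. This composite is
\[\pi_{n+1}(J_d\Sigma K^n)\to\pi_{n+1}(J_d\Sigma K^n,J_d\Sigma K^{n-1})\cong H_n(K^n,K^{n-1})=H_n(K),\]
where the isomorphism is the relative Hurewicz map. Hence the boundary map from the relative group to $\pi_n(J_d\Sigma K^{n-1})$ vanishes. This says that $\sigma_{K^{n-1}}$ kills the attaching map of every $n$-cell. By Lemma~\ref{lem:inject}, these attaching maps suspend to zero, which completes the induction. By (F4), $\Sigma K$ is a wedge of spheres, and hence so is $\Sigma\Omega X$.

It follows that the ring $H_*(\Omega\Sigma\Omega X)$ is generated by spherical classes. The loop of the evaluation map $\Sigma\Omega X\to X$ has a right inverse, so the same is true of $H_*(\Omega X)$. Let $\mathfrak L\subset H_*(\Omega X)$ be the Hurewicz image, and choose a homogeneous basis of $\mathfrak L$, ordered by degree. Consider the ordered monomials in this basis in which each element of odd degree occurs at most once. They span $H_*(\Omega X)$, because $\mathfrak L$ is closed under graded commutators and $2$ is invertible. They are linearly independent over $\QQ$ by the theorems of Milnor--Moore and Poincar\'e--Birkhoff--Witt. So they form a basis.

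Represent the basis elements of odd degree by maps $S^{2k-1}\to\Omega X$, and those of even degree by loop maps $\Omega S^{2k+1}\to\Omega X$. The ordered product of these maps is a homology isomorphism of nilpotent spaces, hence an equivalence.
\end{proof}

\section{Two small examples}\label{sec:examples}
The first example isolates the mechanism behind \autoref{thm:main} for a finite set of primes. The second one concerns the bounds in \autoref{thm:split}.

\begin{example}
Let $N>1$ be a product of distinct odd primes and let $P=P^3(N)$. Up to homotopy, this is the suspension of the complex $\Delta_1$ of \cite{Ka}. Consider the $6$-dimensional complex $X=J_2P$.

The quotient map $P\times P\to X$ restricts to the inclusion of $P$ on both axes. So all classes in the image of $H_*(\Omega P;\FF_p)\to H_*(\Omega X;\FF_p)$ commute in the graded sense. Further, $H^3(X;\ZZ)=H^3(P;\ZZ)=\ZZ/N$. Let $x$ be the cohomology suspension of a generator. For $p\mid N$, apply Lemma~\ref{lem:nonzero} to the class $v$ of the top cell of $P^2(N)\subset\Omega P$. We get $px=0$ and $x^p\neq0$ in $H^*(\Omega X;\Zp)$.

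Thus $\Omega X$ has no Anick decomposition at the primes dividing $N$, while it is $p$-locally contractible at all other primes. In particular, the assumption on torsion in \autoref{thm:split}(3) cannot be traded for a larger bound in terms of $d$.
\end{example}

\begin{example}
Let $X=\Sigma\mathbb{C}P^p$, which has dimension $d=2p+1$ and torsion-free loop space homology. By the James splitting, $\mathbb{C}P^p$ is a stable retract of $\Omega X$. So $\mathcal P^1$ is non-zero on $H^2(\Omega X;\FF_p)$, and all three conclusions of \autoref{thm:split} fail. Hence the condition $2p\geq d+3$ in part (1) cannot be relaxed to $2p\geq d-1$.
\end{example}

\section{Concluding remarks}\label{sec:remarks}

\subsection{Manifolds}
The obstruction \eqref{eq:bad} passes from a space to every space which retracts onto it. A simply connected finite complex is, up to homotopy, a retract of a simply connected closed smooth manifold, namely of the double of a regular neighbourhood in a Euclidean space of large dimension. So both assertions of \autoref{thm:main} also hold for some closed manifold.

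\subsection{A longer list}
For the complex of \autoref{thm:main} and every prime $p\geq11$, the space $\Sigma^2\Omega X$ is a wedge of spheres and Moore spaces, while $\Sigma\Omega X$ is not. The spaces of \cite{An93,GT}, which fit into fibrations $S^{2n-1}\to T\to\Omega S^{2n+1}$, have cohomology classes satisfying \eqref{eq:bad}. Our obstruction therefore does not exclude decompositions in which they occur.

\begin{question}
Does Anick's conjecture become true if these spaces are added to the list \eqref{eq:list}?
\end{question}

\end{document}
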